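\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Vol{\textup{Vol}}

\begin{document}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The asymptotic Schottky problem in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal A_g$ be the Siegel modular variety with its locally symmetric metric, and let $\mathcal J_g\subset\mathcal A_g$ be the Jacobian locus. Ji and Leuzinger proved that the Hausdorff distance $\delta_g$ between $\mathcal J_g$ and $\mathcal A_g$ is finite, and they asked for an effective bound. We show that $\delta_g$ has the exact order of growth $\sqrt g\log g$, and that the same is true for the hyperelliptic locus. More precisely, the period lattice of every principally polarized abelian variety is within polynomial distortion of that of a product of elliptic curves, while most points of $\mathcal A_g$ have distance at least $(\sqrt3-o(1))\sqrt g\log g$ from $\mathcal J_g$. The proof also replaces Seysen's bound $n^{O(\log n)}$ for the simultaneous reduction of a lattice basis and its dual by a polynomial one.
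\end{abstract}

\section{Introduction}

The {\it Siegel upper half space} $\mathcal H_g$ consists of the complex symmetric $g\times g$ matrices $Z=X+iY$ with $Y$ positive definite. We normalize its $Sp(g,\R)$-invariant metric by
$$ds^2=\textup{tr}\,(Y^{-1}dZ\,Y^{-1}d\overline Z),$$
so that $\mathcal H_1$ has curvature $-1$. The quotient $\mathcal A_g=Sp(g,\Z)\backslash\mathcal H_g$ parametrizes principally polarized abelian varieties, and we write $d$ for its distance function. For $g\geq2$ let $J:\mathcal M_g\to\mathcal A_g$ be the Jacobian map, $\mathcal J_g$ its image, and $\mathcal{HE}_g\subset\mathcal M_g$ the locus of hyperelliptic curves. The {\it Schottky problem} concerns the position of $\mathcal J_g$ in $\mathcal A_g$.

A metric approach to this problem began with Buser and Sarnak \cite{BuS}. Let $m(x)$ be the squared length of a shortest nonzero period of $x\in\mathcal A_g$. They showed that $m\leq\frac3\pi\log(4g+3)$ on $\mathcal J_g$, that this inequality holds only on a part of $\mathcal A_g$ whose relative volume tends to $0$, and that the maximum of $m$ on $\mathcal A_g$ has order $g$. Balacheff, Parlier and Sabourau \cite{BPS} later found almost $g$ independent short periods on every Jacobian.

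Farb \cite[Problem 4.11]{Fa} asked which part of the asymptotic cone of $\mathcal A_g$ is occupied by $\mathcal J_g$. Ji and Leuzinger \cite[Theorems 1.1 and 1.2]{JL} showed that it is the whole cone, by proving that
$$\delta_g:=\sup_{x\in\mathcal A_g}d(x,\mathcal J_g)\qquad\textup{and}\qquad\delta'_g:=\sup_{x\in\mathcal A_g}d(x,J(\mathcal{HE}_g))$$
are finite. Their argument gives no estimate for these numbers, and they left the following question open.

\vspace{1ex}
\noindent{\bf Effective coarse Schottky problem:} {\em Bound $\delta_g$ in terms of $g$.}
\vspace{1ex}

The results of \cite{BuS} give $\delta_g\geq(1-o(1))\log g$, and we know of no effective upper bound in the literature. Our main result determines the order of growth.

\begin{theorem}\label{main}
There is an effectively computable absolute constant $C$ such that
$$\delta_g\leq\delta'_g\leq C\sqrt g\,\log g\qquad\textup{for all } g\geq2.$$
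Conversely, $\delta_g\geq(\sqrt3-o(1))\sqrt g\,\log g$ as $g\to\infty$.
\end{theorem}

Both halves follow from stronger statements. The {\it distortion} between two Euclidean lattices of equal rank is
$$D(L,L'):=\min_T\,\max\{\|T\|,\|T^{-1}\|\},$$
where $T$ runs over the group isomorphisms $L\to L'$ and $\|\cdot\|$ is the operator norm. For the period lattices of points of $\mathcal A_g$ we require in addition that $T$ preserve the symplectic forms.

\begin{theorem}\label{upper}
There is an effectively computable absolute constant $C$ such that for every $x\in\mathcal A_g$ there is a product $y\in\mathcal A_g$ of $g$ elliptic curves with $D(x,y)\leq(2g)^C$.
\end{theorem}

This bound is optimal up to the value of $C$, even if $y$ may be any Jacobian.

\begin{theorem}\label{lower}
Fix $0<\varepsilon<1$. For all $x\in\mathcal A_g$ outside a set whose relative volume tends to $0$ as $g\to\infty$, and all $y\in\mathcal J_g$,
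$$d(x,y)\geq(1-\varepsilon)\sqrt{3g}\,\log g\qquad\textup{and}\qquad D(x,y)\geq g^{1-\varepsilon}.$$
\end{theorem}

The main step towards Theorem \ref{upper} is its analogue for ordinary lattices.

\begin{theorem}\label{lattice}
There is an effectively computable absolute constant $C$ such that every Euclidean lattice $L$ of rank $n$ satisfies $D(L,L')\leq(2n)^C$ for some lattice $L'$ with an orthogonal basis. In particular, $L$ has a basis $(b_i)$ whose dual basis $(b_i^*)$ satisfies $|b_i|\,|b_i^*|\leq(2n)^{2C}$ for all $i$.
\end{theorem}

For the products $|b_i|\,|b_i^*|$, H{\aa}stad and Lagarias \cite{HL} obtained the bound $\exp(O(n^{1/3}))$. Seysen \cite{Se} improved it to $n^{O(\log n)}$, which to our knowledge was the best bound known. Its connection with distortion is developed by Bennett, Dadush and Stephens-Davidowitz \cite{BDS}.

Seysen's recursion loses a polynomial factor at each of $\log n$ scales. We avoid this accumulation by treating all scales simultaneously, in mutually orthogonal summands. The device is a finite form of the Eilenberg swindle, similar to the one used by Dennis and Vaserstein \cite{DV} to shorten products of commutators. Theorem \ref{lower} is proved by comparing volumes. We do not determine the asymptotic constant in Theorem \ref{main}; see Section \ref{remarks}.

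\section{The lattice description of Siegel modular varieties}

A {\it lattice} is a free abelian group $L$ of finite rank with a Euclidean inner product on $L_\R=L\otimes\R$. We write $\det L$ for its covolume, $s(L)$ for the length of a shortest nonzero vector, and $tL$ for $L$ with all lengths multiplied by $t$. The zero lattice has $\det=1$ and $s=\infty$. The dual $L^*$, primitive sublattices $F\subset L$ and quotients $L/F$ carry their natural inner products, and $\oplus$ means orthogonal sum. Clearly $s(F)\geq s(L)$ and $s((L/F)^*)\geq s(L^*)$.

We use the following standard facts about a lattice $L$ of rank $n\geq1$.
\begin{enumerate}
\item[(L1)] $s(L)\leq\sqrt n\,(\det L)^{1/n}$ (Minkowski).
\item[(L2)] $L$ contains $n$ linearly independent vectors of length at most $n/s(L^*)$ (Banaszczyk \cite[Theorem 2.1]{Ban}).
\item[(L3)] If $L$ is filtered by primitive sublattices with successive quotients $Q_j$, then $s(L)\geq\min_js(Q_j)$ and $s(L^*)\geq\min_js(Q_j^*)$.
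\item[(L4)] If $v$ is a shortest nonzero vector, then $s(L/\Z v)\geq s(L)/2$.
\end{enumerate}
For (L3), look at the first step of the filtration that contains a given vector, and argue likewise in $L^*$. For (L4), choose representatives whose component along $v$ has length at most $|v|/2$.

The distortion satisfies $D(L,L'')\leq D(L,L')D(L',L'')$ and
\begin{equation}\label{sum}
D\Big(\bigoplus_jL_j,\bigoplus_jL'_j\Big)\leq\max_jD(L_j,L'_j).
\end{equation}
In the situation of (L3), $L_\R$ is the orthogonal sum of the spaces $(Q_j)_\R$. By changing the inner product on these summands we can therefore replace the $Q_j$ by lattices $Q'_j$, and this distorts $L$ by at most $\max_jD(Q_j,Q_j')$.

A {\it symplectic lattice} is a lattice $\Lambda$ with an integral alternating form $\omega$ such that $x\mapsto\omega(x,\cdot)$ is an isometric isomorphism $\Lambda\to\Lambda^*$. Then $\det\Lambda=1$, and $\omega(x,y)=\langle Ix,y\rangle$ for an orthogonal complex structure $I$. Between symplectic lattices, $D$ always refers to isomorphisms preserving $\omega$. Let $F\subset\Lambda$ be primitive and isotropic, and let $F^\perp$ be its annihilator under $\omega$. Then $F^\perp/F$ is a symplectic lattice, $\Lambda/F^\perp$ is isometric to $F^*$, and
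\begin{equation}\label{three}
\Lambda_\R=F_\R\oplus(F^\perp/F)_\R\oplus IF_\R.
\end{equation}
Every lattice $L$ defines a symplectic lattice
$$H(L):=L\oplus L^*,\qquad\omega((x,\xi),(y,\eta))=\eta(x)-\xi(y),$$
and $D(H(L),H(L'))\leq D(L,L')$.

The space $\mathcal H_g$ is the set of inner products that make the standard $(\Z^{2g},\omega)$ a symplectic lattice. Thus $\mathcal A_g$ is the set of isomorphism classes of symplectic lattices of rank $2g$, and $m=s^2$ (see \cite{BuS}). If $L$ has an orthogonal basis, then $H(L)$ is a product of elliptic curves.

A symplectic isomorphism $T$ has singular values $e^{\pm r_i/2}$ with $r_1\geq\dots\geq r_g\geq0$. In particular $\|T^{-1}\|=\|T\|$. The two points of $\mathcal H_g$ that it compares have distance $|r|=(\sum r_i^2)^{1/2}$. Hence, for $x,y\in\mathcal A_g$,
\begin{equation}\label{compare}
2\log D(x,y)\leq d(x,y)\leq2\sqrt g\,\log D(x,y).
\end{equation}

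\section{Splittings of lattices}

In Sections 3--5 we fix an integer $N\geq2$ and consider lattices of rank at most $5N$. We write $L\approx L'$ if $D(L,L')\leq N^{O(1)}$. All implied constants there are absolute and effective, except that they depend on $c$ when a hypothesis contains an exponent $c$. In every application $c$ is absolute.

\begin{lemma}\label{round}
Let $A,B$ be lattices of rank at most $n$. Every linear map $A_\R\to B_\R$ is within operator norm $n^4/(s(A)s(B^*))$ of a homomorphism $A\to B$.
\end{lemma}

\emph{Proof}. Apply (L2) to $A^*$ and $B$ and take tensor products. This gives a basis of $\textup{Hom}(A_\R,B_\R)$ consisting of at most $n^2$ homomorphisms $A\to B$, each of norm at most $n^2/(s(A)s(B^*))$. Now round the coefficients. \hfill$\Box$

\begin{lemma}\label{split}
Let $L$ have rank at most $n$, let $F\subset L$ be primitive, and put $\beta=n^4/(s(L/F)s(F^*))$. Then $L\to L/F$ has a section of norm at most $1+\beta$, and $D(L,F\oplus L/F)\leq1+\beta$.
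\end{lemma}

\emph{Proof}. In $L_\R=F_\R\oplus(L/F)_\R$ a section has the form $y\mapsto(\phi y,y)$. We may add to $\phi$ any homomorphism $L/F\to F$, so by Lemma \ref{round} we can assume $\|\phi\|\leq\beta$. The isomorphism $(x,y)\mapsto(x+\phi y,y)$ and its inverse have norm at most $1+\beta$. \hfill$\Box$

\begin{lemma}\label{spsplit}
Let $F$ be a primitive isotropic sublattice of a symplectic lattice $\Lambda$, with $s(F^*)\geq N^{-c}$ and $s(F^\perp/F)\geq N^{-c}$. Then $\Lambda\approx H(F)\oplus F^\perp/F$.
\end{lemma}

\emph{Proof}. By (L3) we have $s((F^\perp)^*)\geq N^{-c}$. Lemma \ref{split}, applied to $F^\perp\subset\Lambda$, gives $\sigma:F^*\to\Lambda$ of norm $N^{O(1)}$ with $\omega(x,\sigma\xi)=\xi(x)$ for $x\in F$.

We first make the image of $\sigma$ isotropic. The form $b(\xi,\eta)=\omega(\sigma\xi,\sigma\eta)$ on $F^*$ is integral and alternating, so $b=a_0^t-a_0$ for some integral bilinear form $a_0$. The form $a_0+b/2$ is symmetric. By Lemma \ref{round} there is an integral form $e$ within $N^{O(1)}$ of $\frac12(a_0+b/2)$. Then $a=a_0-e-e^t$ is integral, has norm $N^{O(1)}$, and satisfies $a^t-a=b$. Define $\psi:F^*\to F$ by $\eta(\psi\xi)=a(\xi,\eta)$, and put $\sigma'=\sigma+\psi$. Then
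$$\omega(\sigma'\xi,\sigma'\eta)=b(\xi,\eta)+a(\xi,\eta)-a(\eta,\xi)=0.$$
So $(x,\xi)\mapsto x+\sigma'\xi$ is a symplectic embedding $H(F)\to\Lambda$ of norm $N^{O(1)}$.

For $w\in F^\perp$ define $x_w\in F$ by $\xi(x_w)=\omega(w,\sigma'\xi)$. The map $w\mapsto w-x_w$ vanishes on $F$. It induces a symplectic embedding $F^\perp/F\to\Lambda$ of norm at most $1+\|\sigma'\|$, whose image is $\omega$-orthogonal to that of $H(F)$. The sum of the two embeddings is an isomorphism because the forms are unimodular. Its inverse has the same norm because it is symplectic. \hfill$\Box$

\vspace{1ex}

The next lemma isolates one step of the canonical filtration of Stuhler and Grayson \cite{St,Gra}.

\begin{lemma}\label{cut}
For every lattice $L$ and $t>0$ there is a primitive $F\subset L$ with $s(F^*)\geq1/t$ and $s(L/F)\geq t$. Every symplectic lattice has a primitive isotropic sublattice $F$ with $s(F^*)\geq1$ and $s(F^\perp/F)\geq1$.
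\end{lemma}

\emph{Proof}. Only finitely many primitive sublattices have covolume below a given bound, so we can choose $F$ minimizing $t^{-\textup{rk}\,F}\det F$. For a primitive vector $y\in L/F$, the preimage of $\Z y$ has covolume $|y|\det F$, so $|y|\geq t$. For a primitive $\xi\in F^*$, the kernel of $\xi$ has covolume $|\xi|\det F$, so $|\xi|\geq1/t$. In the symplectic case take $t=1$, minimize among isotropic $F$, and use $y\in F^\perp/F$. \hfill$\Box$

\vspace{1ex}

For $K\geq1$, call $L$ {\it $K$-thick} if $s(L)\geq1/K$ and $s(L^*)\geq1/K$.

\begin{lemma}\label{thick}
Every $K$-thick lattice is within distortion $K$ of a $2$-thick lattice. The same holds for symplectic lattices.
\end{lemma}

\emph{Proof}. Take $F$ from Lemma \ref{cut} with $t=1$. Then
$$s(F)\geq1/K,\quad s(F^*)\geq1,\quad s(L/F)\geq1,\quad s((L/F)^*)\geq1/K.$$
Multiply lengths by $K^{1/2}$ on $F_\R$ and by $K^{-1/2}$ on its orthogonal complement. By (L3) the new lattice is $K^{1/2}$-thick. In the symplectic case use the factors $K^{1/2},1,K^{-1/2}$ on the summands of (\ref{three}), with the same result. After finitely many repetitions the lattice is $2$-thick, and the total distortion is at most $K^{1/2+1/4+\cdots}=K$. \hfill$\Box$

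\section{The distortion of Euclidean lattices}

We show that a thick lattice has, up to polynomial distortion, a large standard summand and a small complement. These two properties together force it to be close to $\Z^n$.

\subsection{Summands and complements}

Let $L$ be $2$-thick of rank $1\leq n\leq N$, and put $M=2N$. Choose a Korkine--Zolotareff flag $0=L_0\subset\dots\subset L_n=L$. This means that $L_j/L_{j-1}$ is generated by a shortest nonzero vector of $L/L_{j-1}$. Write this vector as $d_ju_j$ with $d_j>0$, where $u_1,\dots,u_n$ is an orthonormal basis of $L_\R$. Coordinates will refer to this basis.

By (L4) we have $d_{j+1}\geq d_j/2$. By (L2) and (L1),
\begin{equation}\label{dj}
d_j\leq M,\qquad d_1\cdots d_n\geq M^{-n}.
\end{equation}
It follows from (\ref{dj}) alone that at least $n/2$ indices satisfy $d_j\geq M^{-3}$. Moreover, by adding an element of $L_{j-1}$ to a vector, we can bring each of its first $j-1$ coordinates within $M/2$ of a prescribed value. To do so, adjust the coordinates in decreasing order.

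\begin{proposition}\label{summand}
There are $k\geq n/8$ and a $2$-thick lattice $L'$ with $L\approx\Z^k\oplus L'$.
\end{proposition}

\emph{Proof}. If $n\leq3$, then all $d_j$ lie in $[1/8,6]$, and $L\approx\Z^n$ by Lemma \ref{split}. Let $n\geq4$. We can choose $k\geq(n-2)/4\geq n/8$ indices $p_1<\dots<p_k<n$ with $d_{p_i}\geq M^{-3}$ and $p_{i+1}\geq p_i+2$. Put $q_i=p_i+1$, $q_0=0$ and $\eta=M^{-3}/4$. Then
$$d_{q_i}\geq\eta\quad(1\leq i\leq k),\qquad s(L/L_{q_i})\geq\eta\quad(0\leq i\leq k).$$
Choose $x_i\in L_{q_i}$ with $q_i$-th coordinate $d_{q_i}$, such that all coordinates of $x_i-M^2u_{p_i}$ have absolute value at most $M$. Since $nM\leq M^2/2$, for all $c\in\R^k$ we have
\begin{equation}\label{almost}
\Big|\sum c_ix_i-M^2\sum c_iu_{p_i}\Big|\leq\tfrac12M^2|c|.
\end{equation}
Hence $F=\sum\Z x_i$ satisfies $D(F,\Z^k)\leq2M^2$.

We claim that every $z\in L\setminus F$ has distance at least $\eta^2/(15M^2)$ from $F_\R$. Replace $z$ by an element of $z+F$ that lies in $L_h$ with $h\geq1$ as small as possible. As $x_i$ generates $L_{q_i}/L_{q_i-1}$, the index $h$ is none of the $q_i$. Let $i\geq0$ be maximal with $q_i<h$. Write
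$$z=\sum_lc_lx_l+e,\quad e\perp F_\R,\qquad y=\sum_{l>i}c_lx_l.$$
Since $z\notin L_{q_i}$, its distance from $(L_{q_i})_\R$ is at least $\eta$. Therefore
\begin{equation}\label{far}
\eta\leq|y|+|e|.
\end{equation}
If $i=k$, then $y=0$ and the claim follows.

Otherwise $h<q_{i+1}$. Put $c'=(c_l)_{l\geq i+2}$ and $y'=\sum_{l\geq i+2}c_lx_l$. The orthogonal projection onto the span of the $u_j$ with $j>q_{i+1}$ annihilates $z,x_1,\dots,x_{i+1}$. It fixes $u_{p_l}$ for $l\geq i+2$. So (\ref{almost}) gives $\frac12M^2|c'|\leq|e|$, and hence $|y'|\leq2M^2|c'|\leq4|e|$. The $q_{i+1}$-th coordinate of $z$ also vanishes, so
$$|c_{i+1}|\,d_{q_{i+1}}\leq|y'|+|e|\leq5|e|.$$
Thus $|y|\leq(10M^2/\eta+4)|e|$, and (\ref{far}) proves the claim.

The claim shows that $F$ is primitive and that $s(L/F)\geq N^{-O(1)}$. By Lemma \ref{split}, $L\approx F\oplus L/F$. Since $s((L/F)^*)\geq1/2$, Lemma \ref{thick} applies to $L/F$ and finishes the proof. \hfill$\Box$

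\vspace{1ex}

The complement is built from expansions in base $M$, in the spirit of the gadget matrices of \cite{MP}.

\begin{proposition}\label{complement}
There are $m\leq5n$ and a lattice $\overline L$ with $L\oplus\overline L\approx\Z^m$.
\end{proposition}

\emph{Proof}. Let $m_j$ be the least integer with $M^{m_j}d_j\geq M^2$. By (\ref{dj}) we have $m_j\geq1$ and
$$m:=\sum_j(m_j+1)\leq\sum_j(4-\log_Md_j)\leq5n.$$
For $0\leq l\leq m_j$ choose $v_{j,l}\in L_j$ with $j$-th coordinate $M^ld_j$ and with earlier coordinates of absolute value at most $M/2$. Index the standard basis of $\Z^m$ as $e_{j,l}$, and define $P:\Z^m\to L$ by $Pe_{j,l}=v_{j,l}$. Then $\|P\|\leq N^{O(1)}$. Let $E_j$ be generated by the $e_{i,l}$ with $i\leq j$. The $v_{i,0}$ with $i\leq j$ form a basis of $L_j$, so $P(E_j)=L_j$.

The matrix of the vectors $v_{j,m_j}$ is the sum of a diagonal matrix with entries at least $M^2$ and a strictly triangular matrix of norm at most $M^2/2$. Hence $Sv_{j,m_j}=e_{j,m_j}$ defines a real linear right inverse $S$ of $P$ with $\|S\|\leq1$ and $S((L_j)_\R)\subset(E_j)_\R$. Put $\overline L=\ker P$. Then $P$ induces an isomorphism showing that $\Z^m/\overline L\approx L$. By Lemma \ref{split} it remains to prove $s(\overline L^{\,*})\geq N^{-O(1)}$.

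Filter $\overline L$ by $K_j=\overline L\cap E_j$. The quotient $K_j/K_{j-1}$ has rank $m_j$. For $0\leq l<m_j$, the vector $a=Me_{j,l}-e_{j,l+1}$ satisfies $Pa\in L_{j-1}=P(E_{j-1})$. It is therefore congruent modulo $E_{j-1}$ to some $a'\in K_j$. The difference between $a'$ and $a-SPa$ lies in $(E_{j-1})_\R$ and is annihilated by $P$, so it lies in $(K_{j-1})_\R$. Thus the class of $a'$ in $K_j/K_{j-1}$ has length at most $|a-SPa|\leq N^{O(1)}$.

These $m_j$ classes are linearly independent. Every nonzero dual vector takes a nonzero integer value on one of them, so $s((K_j/K_{j-1})^*)\geq N^{-O(1)}$. Now apply (L3). \hfill$\Box$

\subsection{A cancellation argument}

The following lemma will be used for ordinary and for symplectic lattices. In the first case put $|X|=\textup{rk}\,X$ and $U^k=\Z^k$. In the second put $|X|=\frac12\textup{rk}\,X$ and $U^k=H(\Z^k)$.

\begin{lemma}\label{swindle}
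Let $K\geq1$. Suppose that for every $2$-thick $Y$ with $1\leq|Y|\leq n$ there are $Y'$ and $\overline Y$ such that

\textup{(1)} $Y'$ is $2$-thick, $|Y'|\leq\frac78|Y|$ and $D(Y,U^{|Y|-|Y'|}\oplus Y')\leq K$;

\textup{(2)} $D(Y\oplus\overline Y,U^m)\leq K$ for some $m\leq5|Y|$.

\noindent Then $D(X,U^n)\leq K^{30}$ for every $2$-thick $X$ with $|X|=n$.
\end{lemma}

\emph{Proof}. Put $X_0=X$, $X_{j+1}=X_j'$ and $n_j=|X_j|$. Once $X_j=0$, put $X_{j+1}=\overline X_j=0$. All sums below are then finite. We have $n_{27}\leq(7/8)^{27}n\leq n/36$, and hence
$$\sum_{j\geq28}|X_j\oplus\overline X_j|\leq5\sum_{j\geq28}n_j\leq35n_{27}\leq n-n_{27}.$$
By (1), $X$ is within distortion $K^{27}$ of $U^{n-n_{27}}\oplus X_{27}$. The last inequality shows that the first summand is large enough to apply (2) to all $j\geq28$ at once. By (\ref{sum}) this costs a single factor $K$. For some $a\geq0$ it produces
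$$U^a\oplus X_{27}\oplus\bigoplus_{j\geq28}(\overline X_j\oplus X_j)\;=\;U^a\oplus\bigoplus_{j\geq27}(X_j\oplus\overline X_{j+1}).$$
Now apply (1) to all the $X_j$ on the right at once. At the cost of another factor $K$ we obtain, for some $b\geq0$,
$$U^b\oplus\bigoplus_{j\geq27}(X_{j+1}\oplus\overline X_{j+1}).$$
By (2) and (\ref{sum}), this is within distortion $K$ of $U^n$. \hfill$\Box$

\vspace{1ex}

Propositions \ref{summand} and \ref{complement} verify the hypotheses for ordinary lattices, with one value $K=N^{O(1)}$ for all ranks up to $N$. Together with Lemma \ref{thick} this proves

\begin{proposition}\label{standard}
Every $N^c$-thick lattice $L$ of rank $n\leq N$ satisfies $L\approx\Z^n$.
\end{proposition}

\subsection{The proof of Theorem \ref{lattice}}

Let $N=2n$ and $R=N^5$. Choose an integer $a$ with $s(L^*)\geq R^{-a-1}$, and put $L_a=L$. Suppose $L_j$ is given with $s(L_j^*)\geq R^{-j-1}$. Lemma \ref{cut} with $t=R^j$ yields a primitive $L_{j-1}\subset L_j$ with $s(L_{j-1}^*)\geq R^{-j}$, such that $Q_j=L_j/L_{j-1}$ satisfies
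$$s(Q_j)\geq R^j,\qquad s(Q_j^*)\geq s(L_j^*)\geq R^{-j-1}.$$
By (L2), $L_j=0$ for all sufficiently negative $j$.

Each $R^{-j}Q_j$ is $R$-thick, so $Q_j\approx R^j\Z^{n_j}$ by Proposition \ref{standard}, where $n_j=\textup{rk}\,Q_j$. After one change of inner product of distortion $N^{O(1)}$, we may assume that $Q_j=R^j\Z^{n_j}$ for all $j$. Now (L3) gives the better bound $s(L_{j-1}^*)\geq R^{1-j}$, and Lemma \ref{split} yields
$$D(L_j,L_{j-1}\oplus Q_j)\leq1+N^4/R=1+1/N.$$
At most $n$ of the $Q_j$ are nonzero, so $D(L,\bigoplus_jQ_j)\leq(1+1/N)^n<2$. This proves the first assertion. For the second, transport an orthogonal basis of $L'$ to $L$. \hfill$\Box$

\section{The distance to products of elliptic curves}

Put $N=2g$ and $M=2N$. We first treat the thick part of $\mathcal A_g$.

\begin{proposition}\label{spstandard}
Every $2$-thick symplectic lattice of rank $2g$ is within distortion $N^{O(1)}$ of $H(\Z^g)$.
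\end{proposition}

\emph{Proof}. We verify the hypotheses of Lemma \ref{swindle} for a $2$-thick symplectic lattice $\Lambda$ of rank $2n$, where $1\leq n\leq g$.

(1) Define primitive isotropic sublattices $0=F_0\subset\dots\subset F_n$ by letting $F_j/F_{j-1}$ be generated by a shortest nonzero vector of $F_{j-1}^\perp/F_{j-1}$. Let $d_j$ be its length. Applying (L1) to these quotients and to $F_n$ shows that (\ref{dj}) holds. So $d_j\geq M^{-3}$ for some $j\geq n/2$. Put $F=F_j$. Then $s(F^\perp/F)\geq M^{-3}/2$ by (L4), and $F$ is $M$-thick by (L3). Lemma \ref{spsplit}, Proposition \ref{standard} and Lemma \ref{thick} give
$$\Lambda\approx H(F)\oplus F^\perp/F\approx H(\Z^j)\oplus\Lambda'$$
with $\Lambda'$ a $2$-thick symplectic lattice of rank at most $n$.

(2) As in the theory of Witt groups, let $\overline\Lambda$ be $\Lambda$ with the form $-\omega$. The diagonal $F\subset\Lambda\oplus\overline\Lambda$ is primitive and satisfies $F^\perp=F$. It is isometric to $\sqrt2\,\Lambda$, and hence $4$-thick. By Lemma \ref{spsplit} and Proposition \ref{standard}, $\Lambda\oplus\overline\Lambda\approx H(F)\approx H(\Z^{2n})$. \hfill$\Box$

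\subsection{The proof of Theorem \ref{upper}}

Let $\Lambda$ be the symplectic lattice of $x$, and take $F$ from Lemma \ref{cut}. By Lemma \ref{spsplit}, $\Lambda\approx H(F)\oplus F^\perp/F$. The second summand is $1$-thick, so it is within distortion $N^{O(1)}$ of some $H(\Z^k)$ by Proposition \ref{spstandard}. By Theorem \ref{lattice}, $F\approx F'$ for a lattice $F'$ with an orthogonal basis. Thus $\Lambda\approx H(F'\oplus\Z^k)$, which is a product of elliptic curves. \hfill$\Box$

\section{The volume of neighbourhoods of $\mathcal J_g$}

In this section $h=3g-3$. The closure $\overline{\mathcal J_g}\subset\mathcal A_g$ is an irreducible subvariety of dimension $h$, and $\overline{\mathcal J_g}\setminus\mathcal J_g$ has smaller dimension \cite{Ba}. We first bound its $2h$-dimensional volume. The comparison with Weil--Petersson volumes follows an idea of Grushevsky \cite{Gru}.

\begin{lemma}\label{vol}
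$\Vol_{2h}(\overline{\mathcal J_g})\leq g^{O(g)}$.
\end{lemma}

\emph{Proof}. Let $\lambda$, $\Delta$ and $\kappa=12\lambda-\Delta$ be the Hodge class, the boundary class and the first Mumford class on the Deligne--Mumford compactification of $\mathcal M_g$. The K\"ahler form of $\mathcal A_g$ is $4\pi$ times the first Chern form of the Hodge metric. The integral over $\mathcal M_g$ of the $h$-th power of this Chern form is the intersection number $\lambda^h$; see \cite{Mu} and \cite[\S5]{Ko}. Allowing a factor $2$ for generic automorphisms, the volume is at most $2(4\pi)^h\lambda^h/h!$.

By \cite{CH}, the class $a\lambda-b\Delta$ is ample when $a>11b>0$. So $\lambda$ and $11\lambda-\Delta$ are nef. Their sum is $\kappa$, and therefore $\lambda^h\leq\kappa^h$. Finally, $\kappa^h/h!\leq e^{O(g)}(2g)!$ by \cite{ST}. \hfill$\Box$

\begin{proposition}\label{cover}
For $0<\tau\leq1$, the set $\{y\in\mathcal J_g\mid s(y)\geq\tau\}$ is covered by at most $e^{O(g^2)}\tau^{-12g}$ balls of radius $1$ in $\mathcal A_g$.
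\end{proposition}

\emph{Proof}. Let $\Gamma(3)\subset Sp(g,\Z)$ be the principal congruence subgroup of level $3$. Its index is at most $3^{4g^2}$. We claim that every $\gamma\neq1$ in $\Gamma(3)$ moves each $p\in\mathcal H_g$ with $s(p)\geq\tau$ by at least $\tau^2/(3g)$.

Regard $\gamma$ as an automorphism of the lattice of $p$, with singular values $e^{\pm r_i/2}$. We may assume that its displacement $|r|$ is at most $1$. Then $\|\gamma\|<2$, so the integral endomorphism $(\gamma-1)/3$ has norm less than $1$ and is nilpotent. Hence $\gamma$ is unipotent and triangular in an orthonormal basis. In the Frobenius norm,
$$\|\gamma-1\|_F^2=\|\gamma\|_F^2-2g=\sum_i(2\cosh r_i-2)\leq2|r|^2.$$
On the other hand, by (L2), $\gamma$ moves some lattice vector of length at most $2g/\tau$. So $\|\gamma-1\|\geq\tau^2/(2g)$, and the claim follows.

Thus the open ball of radius $\rho=\tau^2/(6g)$ about $p$ embeds in $\Gamma(3)\backslash\mathcal H_g$. Suppose that $p$ lies over $\mathcal J_g$. Realize $\mathcal H_g$ as the domain of complex symmetric matrices $W$ with $\|W\|<1$, with $p$ at the origin. The metric becomes
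$$4\,\textup{tr}\big((1-W\overline W)^{-1}dW\,(1-\overline WW)^{-1}d\overline W\big).$$
Where $\|W\|_F\leq1/2$, it lies between $4$ and $9$ times the Euclidean metric $\|dW\|_F^2$. So our ball contains the Euclidean ball of radius $\rho/3$. By Lelong's inequality \cite[Chapter 3, \S2]{GH}, an analytic set of pure dimension $h$ through the centre of that ball has volume at least $\pi^h(\rho/3)^{2h}/h!$ in it.

Now take $k$ points of the given set with mutual distances at least $1$. The balls of radius $\rho$ about lifts of these points to $\Gamma(3)\backslash\mathcal H_g$ are disjoint. Measuring the preimage of $\overline{\mathcal J_g}$ in them gives
$$k\,\pi^h(\rho/3)^{2h}/h!\leq3^{4g^2}\,\Vol_{2h}(\overline{\mathcal J_g}).$$
By Lemma \ref{vol}, $k\leq e^{O(g^2)}\tau^{-12g}$. A maximal such family gives the required centres. \hfill$\Box$

\subsection{The proof of Theorem \ref{lower}}

By \cite{BuS}, the set where $s(x)<1$ has relative volume tending to $0$. So consider a point $x$ with $s(x)\geq1$ for which one of the two inequalities fails. Then there is a symplectic isomorphism from $x$ to some $y\in\mathcal J_g$ with
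$$|r|\leq(1-\varepsilon)\sqrt{3g}\,\log g\qquad\textup{or}\qquad r_1\leq2(1-\varepsilon)\log g.$$
Put $\theta(r)=\sum_i(g+1-i)r_i$. In both cases
$$|r|\leq2\sqrt g\,\log g\qquad\textup{and}\qquad\theta(r)\leq(1-\varepsilon)(g+1)^2\log g,$$
where in the first case we use the Cauchy--Schwarz inequality and $\sum_{i\leq g}i^2\leq(g+1)^3/3$.

In particular $s(y)\geq\tau:=\exp(-\sqrt g\log g)$. By Proposition \ref{cover}, $y$ is within distance $1$ of one of $e^{O(g^2)}$ fixed centres. Passing from $y$ to this centre changes each $r_i$ by at most $1$. So, for large $g$, the point $x$ lies in the image of one of $e^{O(g^2)}$ congruent regions $B\subset\mathcal H_g$, each defined relative to a lift of a centre by
$$|r|\leq3\sqrt g\,\log g,\qquad\theta(r)\leq(1-\varepsilon)g^2\log g+O(g^2).$$

The Jacobian determinant of the exponential map of $\mathcal H_g$ is $\prod_\alpha(\sinh\alpha)/\alpha$. Here $\alpha$ runs over the positive roots $r_i$ and $(r_i\pm r_j)/2$ for $i<j$, each of multiplicity one \cite{He}. These roots add up to $\theta(r)$, so the determinant is at most $e^{\theta(r)}$. A Euclidean ball of radius $t$ in dimension $q$ has volume at most $(2\pi et^2/q)^{q/2}$. With $q=g(g+1)$ and $t=3\sqrt g\log g$ we obtain
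$$\log\Vol(B)\leq(1-\varepsilon)g^2\log g-\tfrac12g^2\log g+O(g^2\log\log g).$$
In our normalization, Siegel's volume formula \cite{Si} reads
$$\Vol(\mathcal A_g)=2^{1+g(g-1)/2}\prod_{k=1}^g(k-1)!\,\pi^{-k}\zeta(2k),$$
so that $\log\Vol(\mathcal A_g)=\frac12g^2\log g+O(g^2)$. The points $x$ under consideration therefore have relative volume at most
$$\exp\big(-\varepsilon g^2\log g+O(g^2\log\log g)\big),$$
which tends to $0$. \hfill$\Box$

\subsection{The proof of Theorem \ref{main}}

Every product of $g$ elliptic curves is a limit of Jacobians of smooth hyperelliptic curves \cite[\S4.2]{JL}. Hence Theorem \ref{upper} and (\ref{compare}) give $\delta'_g\leq2C\sqrt g\log(2g)$, with $C$ as in Theorem \ref{upper}. The inequality $\delta_g\leq\delta'_g$ is clear. The lower bound follows from Theorem \ref{lower}, since $\varepsilon$ is arbitrary. \hfill$\Box$

\section{Remarks on the asymptotic constant}\label{remarks}

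The function $2\log D$ is the distance on $\mathcal A_g$ induced by the Kobayashi metric of $\mathcal H_g$. Theorems \ref{upper} and \ref{lower} therefore also give the order of growth for this metric: the Hausdorff distance between $\mathcal J_g$ and $\mathcal A_g$ lies between $(2-o(1))\log g$ and $O(\log g)$.

For the Riemannian metric it is natural to ask whether
$$\delta_g\sim\delta'_g\sim\sqrt{3g}\,\log g.$$
The proof of Theorem \ref{lower} shows that balls in $\mathcal H_g$ of substantially smaller radius have much less volume than $\mathcal A_g$. A matching upper bound would say that neighbourhoods of $\mathcal J_g$ fill $\mathcal A_g$ essentially as soon as this obstruction disappears. We have not proved this, even for most points of $\mathcal A_g$. The two applications of Lemma \ref{swindle} make our constant $C$ large, and a sharp value seems to require a different method.

\end{document}
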